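# Linear Chabauty without a rank hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a curve of genus at least 2 over a number field, and let $p$ be a prime of good reduction. We prove that, for all large $n$, Chabauty's method cuts out a finite set on every cover of $X$ arising in a $p^n$-descent. Only integrals of holomorphic differentials are used. There is no hypothesis on the Mordell–Weil rank, the shape of the curve or the number field.

## 1. Introduction

Unless stated otherwise, curves are smooth, projective and geometrically connected.

### 1.1. Known results

Gajović and Müller [GM, Theorem 1.1] consider $y^2=f(x)$, where $f\in\mathbb Z[x]$ has degree $2g+2$ and square leading coefficient. If the Mordell–Weil rank $r$ equals $g$, they construct from single Coleman integrals a nontrivial function that maps the integral points into a computable finite set. Their version over number fields [GM, Theorem 5.1] also needs a rank bound, and the locus it defines need not be finite.

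The strongest related results we know are these.

* Leonhardt and Lüdtke [LL] extend the method to $S$-integral points on affine curves $X\setminus D$. Over $\mathbb Q$ they require $r+\#S<g+\#|D|+n_2(D)-1$, where $n_2(D)$ counts pairs of complex cusps.
* Over a field of degree $d$, Dogra [Do] proves a finiteness result for Siksek's version [Si] of Chabauty's method. He assumes that $r\le d(g-1)$ and that there are no nonzero geometric homomorphisms between distinct conjugates of the Jacobian.
* Poonen [Po] removes the rank condition for $\mathbb P^1\setminus\{0,1,\infty\}$ over $\mathbb Q$ by passing to covers. Ellenberg [El] asked whether covers can bring every curve into the Chabauty range. Triantafillou [Tr] gave a conjectural algorithm for the $S$-unit equation over number fields, and raised the possibility of proving Faltings' theorem by descent and Siksek's method.
* Zehavi [Ze] proves that the nonabelian Chabauty–Kim loci of pointed curves of genus at least 2 over $\mathbb Q$ are finite in sufficiently large depth. These loci are defined by iterated integrals. Dogra's corresponding result over general number fields assumes a conjecture of Bloch–Kato or Jannsen.

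### 1.2. New results

Let $K$ be a number field and put $K_p=K\otimes\mathbb Q_p$. Let $Y/K$ be a curve of genus $g_Y\ge2$, with Jacobian $J_Y$ and canonical class $\kappa_Y$. Define
$$\lambda_Y:Y(K_p)\to \operatorname{Lie}(J_Y)\otimes_{\mathbb Q}\mathbb Q_p,\qquad \lambda_Y(Q)=\frac{\log[(2g_Y-2)Q-\kappa_Y]}{2g_Y-2}.$$
Let $L_Y$ be the $\mathbb Q_p$-span of the logarithms of the Selmer group $\varprojlim_k\operatorname{Sel}^{(p^k)}(J_Y/K)$. The *Chabauty set* is
$$\operatorname{Ch}(Y)=\lambda_Y^{-1}(L_Y).$$
It contains $Y(K)$. If $Q_0\in Y(K)$, it also contains the classical set of all $Q$ such that $[Q-Q_0]$ lies in the closure of $J_Y(K)$ in $J_Y(K_p)$.

Let $X/K$ have genus $g\ge2$, with an Abel–Jacobi embedding $X\subset J=J_X$ over $K$. Such an embedding exists whenever $X(K)\neq\emptyset$. Let $S$ be a finite set of places containing those above $p\infty$ and those of bad reduction. For $\xi\in H^1(G_{K,S},J[p^n])$, let $J_\xi\to J$ be the corresponding twist of $[p^n]:J\to J$, and put
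$$Y_\xi=X\times_JJ_\xi .$$
These finitely many curves are the *coverings of level $n$*. By Kummer theory, every point of $X(K)$ lifts to a $K$-point of one of them.

**Theorem A.** *Suppose that $J$ has potentially good reduction at all primes above $p$. There is an $n_0$ such that $\operatorname{Ch}(Y)$ is finite for every covering $Y$ of level $n\ge n_0$.*

Over $\mathbb Q$ this takes the form of [GM, Theorem 1.1].

**Corollary B.** *Let $K=\mathbb Q$ and $n\ge n_0$. Every covering $Y$ of level $n$ with $Y(\mathbb Q_p)\ne\emptyset$ carries a nonzero holomorphic differential $\omega_Y$ over $\mathbb Q_p$ whose integral annihilates $J_Y(\mathbb Q)$. The function*
$$\rho(P)=\prod_Y\ \prod_{Q\in Y(\mathbb Q_p),\ Q\mapsto P}\langle\omega_Y,\lambda_Y(Q)\rangle$$
*is locally analytic on $X(\mathbb Q_p)$, has finitely many zeros, and vanishes on $X(\mathbb Q)$.*

Compared with [GM], the curve and its rank are arbitrary, all rational points are captured, and the locus is finite over every number field. Integral points on hyperbolic affine curves of genus 0 or 1 are covered too: by Chevalley–Weil, they lift to points of a curve of genus at least 2 over a fixed number field.

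**Corollary C.** *Under the hypotheses of Theorem A, the finite descent locus $X(\mathbb A_K)^{\text{f-cov}}$ has finite image in $X(K_p)$.*

Betts and Stix [BS] proved this finiteness, at every finite place, when $K$ contains no CM subfield. Corollary C has no restriction on $K$.

We do not use Faltings' theorem, so Theorem A gives a proof of it by descent and abelian Chabauty. There are two limitations. Our proof gives no bound for $n_0$, so unlike [GM] it does not provide a practical algorithm. Also, we construct annihilating differentials directly, and do not prove the inequality $\operatorname{rank}J_Y(K)<g_Y$ asked for in [El].

### 1.3. The method

If Chabauty's method failed all the way up a tower of coverings, norm-compatible global cohomology classes would produce norm-compatible local points on the Jacobians. In §3 we show that such local points form a finitely generated $\mathbb Z_p$-module. In §§4–5 we show that the global classes would produce a module of infinite rank.

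Ellenberg [El] suggested studying these towers by noncommutative Iwasawa theory, and identified the condition at $p$ as the difficulty. Iwasawa theory enters nonabelian Chabauty through work of Coates–Kim and [Ze]. The link between deep ramification and universal norms is due to Coates–Greenberg [CG]. Lemma 3.2 is related to He's perfectoidness criterion for Galois towers [He]. The Frobenius substitution in §4 is a device from Chai's work on rigidity of formal groups. The use of Ax–Schanuel in §6 follows Dogra [Do] and Hast.

## 2. Differentials attached to cohomology classes

Write $M^\wedge=\varprojlim M/p^kM$. The rank of a $\mathbb Z_p$-module $M$ is $\dim_{\mathbb Q_p} M[1/p]$.

Let $\operatorname{Ann}(Y)\subset H^0(Y,\Omega^1)\otimes_{\mathbb Q}\mathbb Q_p$ be the annihilator of $L_Y$ under $\operatorname{Tr}_{K_p/\mathbb Q_p}\langle\ ,\ \rangle$. Then $\operatorname{Ch}(Y)$ is the common zero set of the functions $\operatorname{Tr}\langle\omega,\lambda_Y\rangle$ with $\omega\in\operatorname{Ann}(Y)$.

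A finite étale map $u:Y'\to Y$ satisfies $u_*\lambda_{Y'}=\lambda_Y\circ u$, so it maps $\operatorname{Ch}(Y')$ into $\operatorname{Ch}(Y)$. For a finite extension $K'/K$ we have $\operatorname{Ch}(Y)\subset\operatorname{Ch}(Y_{K'})$.

Now let $Y$ be a curve over a finite extension $F$ of $\mathbb Q_p$, and let $t\in H^1(F,T_pJ_Y)$. The local Tate pairing with $t$ is a continuous homomorphism $J_Y(F)\to\mathbb Z_p$. It therefore has the form $x\mapsto\operatorname{Tr}_{F/\mathbb Q_p}\langle\omega(t),\log x\rangle$ for a unique $\omega(t)\in H^0(Y,\Omega^1)$. This is the dual exponential of Bloch and Kato. It has three properties.

**(E1)** The map $t\mapsto\omega(t)$ commutes with finite extension of $F$. It also commutes with pushforward along finite étale maps, which on differentials is the trace. Both statements follow from the projection formula.

**(E2)** We have $\omega(t)=0$ if and only if $t\in J_Y(F)^\wedge$. Indeed, after inverting $p$ the Kummer image is its own annihilator, and its cokernel $T_pH^1(F,J_Y)$ is torsion-free.

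**(E3)** If $Y$ is defined over $K$ and $t\in H^1(G_{K,S},T_pJ_Y)$, then $\omega(t):=(\omega(t_{\mathfrak p}))_{\mathfrak p\mid p}$ lies in $\operatorname{Ann}(Y)$. This is global reciprocity, since $H^1(K_v,V_pJ_Y)=0$ for $v\nmid p$.

## 3. Universal norms in the local tower

Let $F/\mathbb Q_p$ be finite. Let $Y_0/F$ have genus $g\geq2$, and suppose that its Jacobian $J$ extends to an abelian scheme $\mathcal J/\mathcal O_F$, with formal group $\widehat J$. Embed $Y_0$ in $J$ using an $F$-rational point. Put $Y_n=[p^n]^{-1}(Y_0)\subset J$, and let $J_n$ be the Jacobian of $Y_n$.

**Theorem 3.1.** *The $\mathbb Z_p$-module $\varprojlim_nJ_n(F)^\wedge$, formed with the pushforward maps, is finitely generated.*

We use the following known results.

**(L1)** A Brauer class on a curve over $F$ that vanishes at every closed point is zero [Li].

**(L2)** If $\bar E$ is an algebraically closed rank-one valued extension of $\bar F$, then $\Omega_{\mathcal O_{\bar E}/\mathcal O_{\bar F}}$ is torsion-free and the cotangent complex has no higher homology [GR, 6.5.8, 6.5.20].

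**(L3)** If $E$ is a rank-one valued extension of $F$ with $\Omega_{\mathcal O_{\bar E}/\mathcal O_E}=0$, then its completion is perfectoid [GR, 6.6.2, 6.6.6]. A perfectoid field has $p$-cohomological dimension at most 1, by tilting [Sc, Theorem 3.7].

**(L4)** There is a module isomorphism $\Omega_{\mathcal O_{\bar F}/\mathcal O_F}\cong\bar F/\mathcal O_{\bar F}$. Pulling back invariant differentials of $\mathcal J$ along torsion points gives an equivariant map
$$\theta:T_pJ\to\operatorname{Lie}(J)\otimes_F\mathbb C_p(1),\qquad \theta((\kappa_n)_n)(\omega)=(\kappa_n^*\omega)_n.$$
The kernel of its $\mathbb C_p$-linear extension is the Hodge–Tate summand of weight zero [Fo].

The map $\theta$ is injective on $T_p\widehat J$. Indeed, its kernel is Hodge–Tate of weight zero, so inertia acts on it through a finite quotient by Sen's theorem [Se]. But $\widehat J$ has only finitely many torsion points over a discretely valued extension of $F$.

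**Lemma 3.2.** *Let $\mathbf C\supset\mathbb C_p$ be a complete algebraically closed rank-one valued field. Let $y_n\in Y_n(\mathbf C)$ satisfy $py_{n+1}=y_n$, and let $M$ be the closure of $E=F(y_0,y_1,\dots)$. Then either $\operatorname{Br}(M)[p^\infty]=0$, or all the $y_n$ are torsion of order prime to $p$.*

*Proof.* **Case 1: $y_0\in Y_0(\mathbb C_p)$.** Then $M\subset\mathbb C_p$. By Ax–Sen–Tate, $M$ is the completion of an algebraic extension $L/F$. If $p^\infty$ divides $[L:F]$, local class field theory gives $\operatorname{Br}(M)[p^\infty]=0$. Otherwise, after enlarging $F$ inside $L$, we may assume that $[L:F]$ is prime to $p$. In particular $L/F$ is tame.

Let $k$ and $k_L$ be the residue fields. The field generated by $\mathcal J(\bar k)[p^\infty]$ is a pro-$p$ extension of a finite extension of $k$. Hence $\mathcal J(k_L)[p^\infty]$ is finite. The $p$-primary parts of the reductions of the $y_n$ are infinitely $p$-divisible in this finite group, so they vanish. Thus there is an integer $N$ prime to $p$ with $u_n:=Ny_n\in\widehat J(\mathcal O_M)$ for all $n$.

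Let $\varpi$ be a uniformizer of $F$. By tameness, every element of $\mathcal O_M/\varpi$ is uniquely a finite sum $\sum c_i\varpi^i$, with $c_i\in\bar k$ and $i\in\mathbb Z_{(p)}\cap[0,1)$. Here we have fixed compatible prime-to-$p$ roots of $\varpi$.

Modulo $\varpi$, multiplication by $p^s$ factors through the $s$-th power of Frobenius. Since $u_n=p^su_{n+s}$, every exponent $i$ occurring in a coordinate of $u_n$ is positive and lies in $p^s\mathbb Z_{(p)}$ for all $s$. No such exponent exists, so $u_n\equiv0\pmod\varpi$ for all $n$. Then $u_n=p^su_{n+s}\equiv0\pmod{\varpi^{s+1}}$ for all $s$, so $u_n=0$.

**Case 2: $y_0\notin Y_0(\mathbb C_p)$.** We show that $M$ is perfectoid. Let $\bar E\subset\mathbf C$ be the algebraic closure of $E$, and put $\Omega=\Omega_{\mathcal O_{\bar E}/\mathcal O_F}$. By (L2) and (L4),
$$\Omega_{\rm tors}=\mathcal O_{\bar E}\otimes_{\mathcal O_{\bar F}}\Omega_{\mathcal O_{\bar F}/\mathcal O_F}\cong\bar E/\mathcal O_{\bar E},\qquad \Omega/\Omega_{\rm tors}\subset\Omega_{\bar E/\bar F}\cong\bar E. \tag{1}$$

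Let $D$ be the module of invariant differentials of $\mathcal J$. For $y\in J(\bar E)=\mathcal J(\mathcal O_{\bar E})$ and $\omega\in D\otimes\mathcal O_{\bar E}$, the element $y^*\omega\in\Omega$ is additive in $y$ and linear in $\omega$.

Let $\Omega'\subset\Omega$ be the submodule generated by all $y_n^*\omega$. It maps to zero in $\Omega_{\mathcal O_{\bar E}/\mathcal O_E}$, so by (L3) it suffices to prove $\Omega'=\Omega$. The image of $\Omega'$ in $\Omega_{\bar E/\bar F}$ is nonzero and $p$-divisible, so it is everything. It remains to prove $\Omega_{\rm tors}\subset\Omega'$.

Suppose not. By (1), some power $p^c$ kills $\Omega'\cap\Omega_{\rm tors}$. Let $D_0\subset D\otimes\mathcal O_{F(y_0)}$ be the annihilator of the tangent line to $Y_0$ at $y_0$. For $\omega\in D_0$ the element $y_0^*\omega$ is torsion, and hence so is each $y_n^*\omega$. Therefore
$$y_n^*\omega=p^c\,y_{n+c}^*\omega=0\qquad(\omega\in D_0,\ n\ge0). \tag{2}$$

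Let $s$ lie in the inertia group of $\bar E/\bar F(y_0)$. Then $\kappa=(sy_n-y_n)_n$ lies in $T_p\widehat J$. Applying $s$ to (2) and subtracting gives $\kappa_n^*\omega=0$ for all $\omega\in D_0$. By (1), the vector $\theta(\kappa)$ lies on the tangent line to $Y_0$ at $y_0$.

That line is the image of $y_0$ under the canonical map $Y_0\to\mathbb P(\operatorname{Lie}J)$, which is finite because $g\geq2$. Since $y_0\notin Y_0(\mathbb C_p)$, the line is not defined over $\mathbb C_p$. Hence $\theta(\kappa)=0$, and so $\kappa=0$. Thus inertia fixes every $y_n$. Equivalently, $y_n\in\mathcal J(\mathcal O^{\rm sh})$, where $\mathcal O^{\rm sh}$ is the strict henselization of $\mathcal O_{\bar F(y_0)}$.

Choose $x\in\bar F(y_0)\setminus\bar F$. Then $x\notin\mathbb C_p$, so $\delta=\inf_{a\in\bar F}|x-a|$ is positive. Factoring into linear factors gives $|d\varphi/dx|\le|\varphi|/\delta$ for all $\varphi\in\bar F(x)$. So $d/dx$ extends to a bounded derivation of the completion of $\bar F(x)$, and then of every finite extension of that completion. Consequently, for large $b$, the derivation $\partial=p^b\,d/dx$ preserves $\mathcal O_{\bar F(y_0)}$.

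The derivation $\partial$ extends to the ind-étale algebra $\mathcal O^{\rm sh}$. For $0\ne\omega\in D$ we obtain
$$\langle\partial,y_0^*\omega\rangle=p^n\langle\partial,y_n^*\omega\rangle\in p^n\mathcal O^{\rm sh}\qquad\text{for all }n.$$
So the left side is zero. This is impossible, because it pairs a nonzero vector field with a nonzero differential on the curve $Y_{0,\bar F}$. ∎

*Proof of Theorem 3.1.* Let $T_n\subset Y_n$ be the reduced subscheme of torsion points of order prime to $p$. It is finite by Raynaud's theorem (the Manin–Mumford conjecture) [Ra], and $[p]:T_{n+1}\to T_n$ is an isomorphism. We claim that evaluation gives an injection
$$\varinjlim_n\operatorname{Br}(Y_n)[p^\infty]\hookrightarrow\operatorname{Br}(T_0)[p^\infty]. \tag{3}$$

Let $\alpha\in\operatorname{Br}(Y_m)[p^\infty]$ vanish on $T_m$. For $n\geq m$, let $B_n$ be the set of points $y$ of the compact Berkovich space $Y_n^{\rm an}$ at which $\alpha$ is nonzero in $\operatorname{Br}(\mathcal H(y))$.

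The local ring at $y$ is henselian, and its residue field has the same absolute Galois group as $\mathcal H(y)$ [Be, §2]. So a class that vanishes at $y$ vanishes near $y$. Thus $B_n$ is closed. Clearly $B_{n+1}$ maps into $B_n$.

If every $B_n$ were nonempty, compactness would give compatible points $y_n\in B_n$. The henselian field $\bigcup\mathcal H(y_n)$ has the same absolute Galois group as its completion $M$, so $\alpha$ would be nonzero in $\operatorname{Br}(M)$. Lemma 3.2 would give $y_m\in T_m$, a contradiction. Hence some $B_n$ is empty, and $\alpha$ vanishes on $Y_n$ by (L1). This proves (3).

Since $Y_n(F)\ne\emptyset$, we have $H^1(F,J_n)=\operatorname{Br}(Y_n)/\operatorname{Br}(F)$, compatibly with pullback. The target of (3) is a finite power of $\mathbb Q_p/\mathbb Z_p$, so $\varinjlim H^1(F,J_n)[p^\infty]$ is cofinitely generated. By Tate duality, its Pontryagin dual is $\varprojlim J_n(F)^\wedge$. ∎

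## 4. A lemma on the affine group

Put $m=2g$ and
$$\mathcal A=\mathbb Z_p^m\rtimes\operatorname{GL}_m(\mathbb Z_p),\qquad\Lambda=\mathbb Z_p[[\mathcal A]],\qquad R_n=\mathbb Z_p[(\mathbb Z/p^n)^m],\qquad R=\varprojlim R_n.$$
The affine action of $\mathcal A$ on $\mathbb Z_p^m$ makes $R$ and $R_n$ into left $\Lambda$-modules. The ring $R$ is a commutative domain.

**Lemma 4.1.** *If $0\ne f\in\Lambda$ and $0\ne h\in R$, then $f\cdot(hR)$ has infinite rank.*

*Proof.* After dividing by powers of $p$, we may assume that $f$ and $h$ are nonzero modulo $p$. It suffices to show that the reduction of $f\cdot(hR)$ is infinite-dimensional. So we work in $R/p=\mathbb F_p[[T_1,\dots,T_m]]$, with maximal ideal $\mathfrak m$. The element $x\in\mathbb Z_p^m$ corresponds to $[x]=\prod(1+T_i)^{x_i}$. Below, $q$ denotes a power of $p$.

*First we find $r_0$ with $fr_0\neq0$.* Writing an affine map as $x\mapsto v_0+\sum x_iv_i$ identifies $\mathcal A$ with a compact open subset of $(\mathbb Z_p^m)^{m+1}$. The measure $f$ thus corresponds to a nonzero power series $\Phi(T^{(0)},\dots,T^{(m)})$ in $m+1$ blocks of $m$ variables. We have
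$$f\cdot[(q,q^2,\dots,q^m)]=\Phi(T,T^q,\dots,T^{q^m}).$$
Substitute $T_i=t^{q^{(i-1)(m+1)}}$. In a fixed order, the variables of $\Phi$ become $t,t^q,t^{q^2},\dots$.

Choose the monomial of $\Phi$ with least last exponent, then least next-to-last exponent, and so on. If $q$ exceeds all its exponents, this monomial alone has the smallest degree in $t$. So the result is nonzero, and we have found $r_0$.

*Next we move into $hR$.* The group $\operatorname{GL}_m(\mathbb Z_p)$ acts on $\operatorname{gr}_{\mathfrak m}(R/p)$ through $\operatorname{GL}_m(\mathbb F_p)$. Replace $h$ by its multiple $\prod_A A(hT_1)$, where $A$ runs over a set of lifts of $\operatorname{GL}_m(\mathbb F_p)$ containing the identity. Then $h$ has order $e>0$, and $A(h)\equiv h\pmod{\mathfrak m^{e+1}}$ for all $A\in\operatorname{GL}_m(\mathbb Z_p)$.

If $a\in\mathcal A$ has linear part $A$, then
$$a(h^qr_0)=A(h)^q\,a(r_0)\equiv h^q\,a(r_0)\pmod{\mathfrak m^{(e+1)q}}.$$
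Integrating over $a$ gives the same congruence with $f$ in place of $a$. For $q>\operatorname{ord}(fr_0)$, the element $f(h^qr_0)$ therefore has order $eq+\operatorname{ord}(fr_0)$. These orders are distinct, so these elements are linearly independent. ∎

## 5. Constructing annihilating differentials

Return to Theorem A. By §2 we may enlarge $K$ and $S$. From now on we assume that $K$ is totally imaginary, $X(K)\ne\emptyset$, $J$ has good reduction above $p$, and all geometric endomorphisms of $J$ are defined over $K$.

For each $\xi$ of positive level, fix an isomorphism of torsors $J_\xi/J[p]\cong J_{p\xi}$, where $p\xi$ has level one less. A *tower* is a sequence $\dots\to Y_1\to Y_0=X$ of coverings linked by the resulting maps. Its geometric deck group is $\Delta=T_pJ$.

Fix a finite extension $F/\mathbb Q_p$ containing the images of all embeddings $\sigma:K\to\bar{\mathbb Q}_p$. Write $Y^\sigma=Y\otimes_{K,\sigma}F$. An element $\omega\in H^0(Y,\Omega^1)\otimes\mathbb Q_p$ has components $\omega_\sigma\in H^0(Y^\sigma,\Omega^1)$.

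**Proposition 5.1.** *Suppose we are given:*

* *a tower $(Y_n)$ and an embedding $\tau$ with $Y_n^\tau(F)\ne\emptyset$ for all $n$;*
* *a nonempty set $I$ of embeddings, with $F$-isomorphisms of towers $\varphi_\sigma:(Y_n^\tau)_{n\ge0}\to(Y_n^\sigma)_{n\ge0}$ for $\sigma\in I$;*
* *finitely many nonzero $G_K$-stable submodules $\Delta_i\subset\Delta$.*

*Let $\mathcal D_n\subset\operatorname{Ann}(Y_n)$ consist of the differentials with trace zero on every $Y_n/\Delta_i$. Then the rank of the $\mathbb Q_p$-linear map*
$$s_n:\mathcal D_n\to H^0(Y_n^\tau,\Omega^1),\qquad s_n(\omega)=\sum_{\sigma\in I}\varphi_\sigma^*\omega_\sigma$$
*is unbounded as $n\to\infty$.*

### 5.1. Cohomology of the tower

Put $Y_n'=Y_n^\tau$. Let $\pi$ be the geometric pro-$p$ fundamental group of $X$, based at a $K$-point. By good reduction outside $S$, the Galois action on $\pi$ factors through $G_{K,S}$. Put $\Pi=\pi\rtimes G_{K,S}$. Let $\Pi'$ be the geometrically pro-$p$ fundamental group of $Y_0'$, an extension of $G_F$ by a pro-$p$ surface group. Both $\Pi$ and $\Pi'$ have finite $p$-cohomological dimension, and finite cohomology with finite $p$-primary coefficients.

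A finite $\Pi$-set $\mathcal E$ corresponds to a finite étale cover $Y\to X$, possibly disconnected. We have $H^i(\pi,\mathbb Z_p[\mathcal E](1))=H^i(Y_{\bar K},\mathbb Z_p(1))$. Since $\operatorname{cd}_pG_{K,S}\le2$, the Hochschild–Serre spectral sequence gives a filtration
$$H^2(\Pi,\mathbb Z_p[\mathcal E](1))\supset\mathrm{Fil}^1\supset\mathrm{Fil}^2$$
with the following properties:

* $\mathrm{Fil}^1$ is the kernel of the map to $H^2(Y_{\bar K},\mathbb Z_p(1))$;
* $\mathrm{Fil}^1/\mathrm{Fil}^2=H^1(G_{K,S},T_p\operatorname{Pic}^0Y)$;
* $\mathrm{Fil}^2$ is a quotient of $H^2(G_{K,S},H^0(Y_{\bar K},\mathbb Z_p(1)))$.

A map of $\Pi$-sets induces pushforward on these pieces. The same holds for $\Pi'$ and $G_F$. In that case, if the cover is geometrically connected, $\mathrm{Fil}^2$ is a quotient of $H^2(F,\mathbb Z_p(1))=\mathbb Z_p$.

The geometric fibre of each tower is a torsor under its deck group. Identifying these fibres with $\mathbb Z_p^m$ gives monodromy homomorphisms $\nu:\Pi\to\mathcal A$ and $\nu':\Pi'\to\mathcal A$. The coefficient module $R_n$ then corresponds to $Y_n$ and to $Y_n'$.

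For $\sigma\in I$, the map $Y_0'\to X^\sigma\to X$ induces $j_\sigma:\Pi'\to\Pi$, after a choice of path. The isomorphism $\varphi_\sigma$ conjugates one deck group to the other, so it is affine on fibres. It therefore gives $a_\sigma\in\mathcal A$ with $\nu\circ j_\sigma=a_\sigma\nu'a_\sigma^{-1}$. For a compact left $\Lambda$-module $M$, define
$$\psi=\sum_{\sigma\in I}a_\sigma^{-1}j_\sigma^*:\ R\Gamma(\Pi,M(1))\to R\Gamma(\Pi',M(1)).$$
This is natural in $M$. For $M=R_n$ it is the sum over $\sigma\in I$ of localization at $\sigma$ followed by $\varphi_\sigma^*$.

Let $\mathcal A_j\subset\mathcal A$ be the kernel of reduction modulo $p^j$.

**Lemma 5.2.** *For $M=\mathbb Z_p[\mathcal A/\mathcal A_j]$, the image of $H^2(\psi)$ has rank at least $(g-1)[\mathcal A:\mathcal A_j]$.*

*Proof.* The set $\mathcal A/\mathcal A_j$ defines covers of $X$ and $Y_0'$. Let $P/K$ and $P'/F$ be their Picard varieties. By Riemann–Hurwitz, $\dim P'\ge(g-1)[\mathcal A:\mathcal A_j]$.

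Each $a_\sigma$ gives an isomorphism $P^\sigma\cong P'$. Summing over $I$ gives a homomorphism
$$u:A=\operatorname{Res}_{K_p/\mathbb Q_p}P_{K_p}\longrightarrow \operatorname{Res}_{F/\mathbb Q_p}P'.$$
Over $\bar{\mathbb Q}_p$ we have $A=\prod_\sigma P^\sigma$, and one component of $u$ is the surjection $(x_\sigma)\mapsto\sum_{\sigma\in I}x_\sigma\in P'$. So $N=(\ker u)^0$ satisfies $\dim A-\dim N\ge\dim P'$.

By Shapiro's lemma, the map induced by $\psi$ on $(\mathrm{Fil}^1/\mathrm{Fil}^2)[1/p]$ is the localization
$$H^1(G_{K,S},V_pP)\to H^1(\mathbb Q_p,V_pA)$$
followed by $u_*$. The target of this localization has dimension $2\dim A$, and a polarization of $P$ gives it a nondegenerate Tate pairing. The local cohomology away from $p$ vanishes. So by Poitou–Tate duality, the image $\mathcal L$ of localization is its own annihilator. In particular $\dim\mathcal L=\dim A$.

By Poincaré reducibility, $\ker u_*=H^1(\mathbb Q_p,V_pN)$. This space has dimension $2\dim N$. The pairing is nondegenerate on it, because a polarization of $A$ restricts to a polarization of $N$. Its isotropic subspace $\mathcal L\cap\ker u_*$ thus has dimension at most $\dim N$. Hence $\dim u_*\mathcal L\ge\dim A-\dim N\ge\dim P'$. ∎

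### 5.2. An Iwasawa cohomology class

Put $\mathcal G=\nu(\Pi)$. For $z\in H^2(\Pi,\mathbb Z_p[[\mathcal G]](1))$ and $r\in R$, let
$$z_n(r)\in H^2(\Pi,R_n(1))$$
be the image of $z$ under the coefficient map $a\mapsto ar$.

**Lemma 5.3.** *There exist such a class $z$, a nonzero $f\in\Lambda$, and $\mathbb Z_p$-linear maps $w_n:H^2(\Pi',R_n(1))\to R_n$, such that $w_n(\psi z_n(r))$ is the image of $fr$ in $R_n$ for all $n$ and all $r\in R$.*

*Proof.* Consider $\mathcal C=R\Gamma(\Pi,\Lambda(1))$ and $\mathcal C'=R\Gamma(\Pi',\Lambda(1))$. By [FK, Proposition 1.6.5], these are perfect complexes of right $\Lambda$-modules, and their formation commutes with derived change of coefficients. Represent them by bounded complexes of finitely generated projective modules, with differentials $d$ and $d'$. Represent $\psi$ by a chain map.

The open normal subgroup $\mathcal A_2$ is uniform. So $\Lambda_0=\mathbb Z_p[[\mathcal A_2]]$ is a Noetherian local domain, with a skew field of fractions $\mathcal Q$. Our complexes are finite free over $\Lambda_0$.

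Harris's theorem (see [BLLS, Theorem 2.1]) says that for any matrix over $\Lambda_0$, the $\mathbb Q_p$-rank of its specialization to $\mathbb Q_p[\mathcal A_2/\mathcal A_j]$, divided by $[\mathcal A_2:\mathcal A_j]$, tends to its rank over $\mathcal Q$. Over any skew field,
$$\operatorname{rank}H^2(\psi)=\operatorname{rank}\begin{pmatrix}d^2&0\\ \psi^2&d'^{\,1}\end{pmatrix}-\operatorname{rank}d^2-\operatorname{rank}d'^{\,1},$$
where superscripts denote degrees. Lemma 5.2 therefore implies $H^2(\psi)\otimes_{\Lambda_0}\mathcal Q\ne0$.

The ring $\Lambda$ is flat over the Noetherian ring $\mathbb Z_p[[\mathcal G]]$, since it is projective as a compact module. By change of coefficients, the image of $H^2(\Pi,\mathbb Z_p[[\mathcal G]](1))$ generates $H^2(\mathcal C)$ over $\Lambda$. Since $\mathcal A_2$ is normal, the $\Lambda_0$-torsion in $H^2(\mathcal C')$ is a $\Lambda$-submodule. So we can choose $z\in H^2(\Pi,\mathbb Z_p[[\mathcal G]](1))$ such that $\psi z$ is not $\Lambda_0$-torsion.

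A finitely generated torsion-free $\Lambda_0$-module embeds in a free module. Hence there is a $\Lambda_0$-linear map $\ell:\operatorname{coker}(d'^{\,1})\to\Lambda_0$ with $\ell(\psi z)\ne0$. The formula
$$w(x)=\sum_{a\in\mathcal A_2\backslash\mathcal A}\ell(xa^{-1})\,a$$
defines a $\Lambda$-linear chain map $w:\mathcal C'\to\Lambda[-2]$ with $f:=w(\psi z)\ne0$. Take $w_n=H^2(w\otimes_\Lambda R_n)$. The class $z_n(r)$ is represented by $z\otimes r$, which gives the required identity. ∎

### 5.3. Proof of Proposition 5.1

Suppose that $\operatorname{rank}s_n\le b$ for all $n$. Take $z$, $f$ and $w_n$ from Lemma 5.3.

Adding $\Delta$ itself to the list of the $\Delta_i$ only shrinks $\mathcal D_n$, so we do this. Choose $0\neq\delta_i\in\Delta_i$ and put $h=\prod_i([\delta_i]-1)\in R$. Then $h\ne0$.

Let $r\in hR$. The kernel of $R\to\mathbb Z_p[[\Delta/\Delta_i]]$ contains $r$, and it is $\mathcal G$-stable because $\Delta_i$ is Galois-stable. So $z_n(r)$ has zero pushforward to each $Y_n/\Delta_i$, and in particular to $X$. Pushforward to $X$ is an isomorphism on geometric $H^2$, so $z_n(r)\in\mathrm{Fil}^1$. Let
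$$t_n(r)\in H^1(G_{K,S},T_pJ_{Y_n}),\qquad t_n'(r)\in H^1(F,T_pJ_{Y_n'})$$
be the images of $z_n(r)$ and $\psi z_n(r)$ in $\mathrm{Fil}^1/\mathrm{Fil}^2$. Both sequences are compatible with pushforward in $n$. By (E1) and (E3),
$$\omega(t_n(r))\in\mathcal D_n,\qquad \omega(t_n'(r))=s_n\big(\omega(t_n(r))\big).$$

Put $M_n=\{r\in hR:\omega(t_n'(r))=0\}$. Each quotient $hR/M_n$ is torsion-free of rank at most $b$, and $M_{n+1}\subset M_n$ by (E1). So the sequence stabilizes at a submodule $M_\infty$ of finite corank in $hR$.

By (E2), the assignment $r\mapsto(t_n'(r))_n$ maps $M_\infty$ into $\varprojlim J_{Y_n'}(F)^\wedge$. The sets $Y_n'(F)$ are compact and nonempty, so they contain a compatible system of points. Taking these points as origins identifies $(Y'_n)$ with a tower as in §3. By Theorem 3.1, the kernel $M'$ of our map on $M_\infty$ still has finite corank in $hR$.

For $r\in M'$, the class $\psi z_n(r)$ lies in the cyclic module $\mathrm{Fil}^2$. By Lemma 5.3, the image of $fM'$ in every $R_n$ has rank at most 1. Two linearly independent elements of $R$ remain independent in some $R_n$, so $fM'$ has rank at most 1. Hence $f\cdot(hR)$ has finite rank, contradicting Lemma 4.1. ∎

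## 6. Proofs of the main results

### Proof of Theorem A

For a curve $Y/K$ put $\mathbf Y=(\operatorname{Res}_{K/\mathbb Q}Y)_{\mathbb Q_p}$. Then $\mathbf Y(\mathbb Q_p)=Y(K_p)$ and $\mathbf Y_F=\prod_\sigma Y^\sigma$. The differential of the function $\operatorname{Tr}\langle\omega,\lambda_Y\rangle$ is the $\mathbb Q_p$-rational form
$$\eta(\omega)=\sum_\sigma\operatorname{pr}_\sigma^*\omega_\sigma.$$
Irreducible components below are taken over $\bar{\mathbb Q}_p$, and forms are restricted to smooth loci.

**Step 1: a tower on which finiteness fails.** Let $Z_n\subset X(K_p)$ be the union of the images of the Chabauty sets of all coverings of level $n$. By §2, $Z_{n+1}\subset Z_n$. The Zariski closures of the $Z_n$ in $\mathbf X$ therefore stabilize. If the stable closure is finite, the theorem follows. Suppose instead that it has an irreducible component $W$ of positive dimension.

For every $n$ there are a covering $Y_n$ of level $n$ and an irreducible component $W_n$ of the preimage of $W$ in $\mathbf Y_n$ such that $\operatorname{Ch}(Y_n)\cap W_n$ is Zariski dense in $W_n$. There are finitely many such pairs at each level, and each maps to such a pair one level lower. By König's lemma we may choose them to form a tower.

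Each $W_n$ has a dense set of $\mathbb Q_p$-points, so it is defined over $\mathbb Q_p$. In particular $Y_n^\sigma(F)\neq\emptyset$ for all $n$ and $\sigma$.

**Step 2: few equations survive on $W_n$.** We claim that
$$e_n:=\dim_{\mathbb Q_p}\{\eta(\omega)|_{W_n}:\omega\in\operatorname{Ann}(Y_n)\}\le\dim W. \tag{4}$$

We use Ax's theorem [Ax; Ki, Theorem 3.8] in the following form. Let $A$ be an abelian variety over an algebraically closed field $k$ of characteristic zero. Let $\gamma\in A(k[[t_1,\dots,t_s]])$ be a germ through the origin that lies in no proper abelian subvariety. Then $\operatorname{trdeg}_kk(\gamma,\log\gamma)\ge\dim A$.

Cover the compact set $\mathbf Y_n(\mathbb Q_p)$ by finitely many affinoid polydiscs on which $\lambda_{Y_n}$ is analytic. In each of them, $\operatorname{Ch}(Y_n)\cap W_n$ is the set of $\mathbb Q_p$-points of the closed analytic subspace of $W_n$ defined by $\lambda_{Y_n}\in L_{Y_n}$. In one of these subspaces the $\mathbb Q_p$-points are Zariski dense in $W_n$. By Noetherianity, it contains a minimal reduced closed subspace $\mathcal Z$ with that property.

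By minimality, $\mathcal Z$ is irreducible and has a smooth $\mathbb Q_p$-point. The formal germ $\gamma$ of $\mathcal Z$ at that point is Zariski dense in $W_n$, since an algebraic subvariety containing the germ contains $\mathcal Z$.

Embed $W_n$ in $\prod_\sigma J_{Y_n}^\sigma$, sending that point to the origin, and let $A$ be the abelian subvariety it generates. Invariant forms on $A$ restrict injectively to $W_n$. The forms $\eta(\omega)$ with $\omega\in\operatorname{Ann}(Y_n)$ vanish along $\gamma$, so $\log\gamma$ lies in a subspace of $\operatorname{Lie}A$ of codimension $e_n$. Ax's theorem gives $\dim A\le\dim W_n+(\dim A-e_n)$, which is (4).

**Step 3: comparing the projections.** Let $B\subset\prod_\sigma J^\sigma$ be the abelian subvariety generated by differences of points of $W$. The image of the geometric fundamental group of the smooth locus of $W$ in $\prod T_pJ^\sigma$ is open in $T_pB$. Indeed, the Albanese variety of a smooth projective model of $W$ surjects onto $B$. This image acts by deck transformations and preserves every $W_n$. So there is a $c$ such that $p^cT_pB$ preserves every $W_n$.

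Choose $\tau$ with $\operatorname{pr}_\tau$ nonconstant on $W$. Put
$$B_0=(\ker\operatorname{pr}_\tau|_B)^0,\qquad A_\sigma=\operatorname{pr}_\sigma(B_0),\qquad H=p^cT_pB_0.$$
Let $I$ be the set of $\sigma$ such that $\operatorname{pr}_\sigma|_W$ is nonconstant and $A_\sigma=0$. It contains $\tau$.

Let $\sigma\in I$. Then $B/B_0\to J^\sigma$ is a surjection between abelian varieties of dimension $g$, hence an isogeny. So $H^0(X^\sigma,\Omega^1)$ and $H^0(X^\tau,\Omega^1)$ pull back to the same space of forms on $W$.

The function field of a curve of genus at least 2 is generated by the expressions $\omega/\omega'$ and $d(\omega/\omega')/\omega''$ in holomorphic differentials. For a nonhyperelliptic curve the ratios suffice. For $y^2=f(x)$ the ratios give $x$, and then $y=dx/(dx/y)$. Thus $X^\sigma$ and $X^\tau$ have the same function field inside $\bar{\mathbb Q}_p(W)$. This gives an isomorphism $\varphi_\sigma:X^\tau\to X^\sigma$ with $\operatorname{pr}_\sigma=\varphi_\sigma\operatorname{pr}_\tau$ on $W$.

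Geometrically, $Y_n^\sigma$ is the maximal abelian étale cover of $X^\sigma$ of exponent $p^n$. So $\varphi_\sigma$ lifts to an isomorphism $Y_n^\tau\to Y_n^\sigma$. Two lifts of the map $W_n\to X^\sigma$ differ by a deck transformation, because $W_n$ is connected. Hence there is a unique lift satisfying
$$\operatorname{pr}_\sigma=\varphi_\sigma\operatorname{pr}_\tau\quad\text{on }W_n. \tag{5}$$
By uniqueness, these lifts are compatible in $n$ and are defined over $F$.

Now suppose $A_\sigma\ne0$. Since all endomorphisms of $J$ are defined over $K$, the subvariety $A_\sigma$ comes from an abelian subvariety of $J$ over $K$. The group $\operatorname{pr}_\sigma(H)$ is open in $T_pA_\sigma$. It therefore contains the image under $\sigma$ of a nonzero $G_K$-stable submodule $\Delta_\sigma\subset\Delta$.

**Step 4: the contradiction.** Apply Proposition 5.1 to the tower $(Y_n)$, the set $I$, the isomorphisms $\varphi_\sigma$ and the submodules $\Delta_\sigma$.

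Let $\omega\in\mathcal D_n$, and suppose that $\eta(\omega)|_{W_n}=0$. The group $H$ acts on $W_n$ through a finite quotient, so we may average this equation over $H$. The terms with $A_\sigma\ne0$ average to zero, because $\omega$ has trace zero on $Y_n/\Delta_\sigma$. The terms with $\operatorname{pr}_\sigma|_W$ constant already vanish on $W_n$. The terms with $\sigma\in I$ are fixed by $H$. By (5), what remains is
$$\operatorname{pr}_\tau^*\,s_n(\omega)=0\quad\text{on }W_n.$$
Since $W_n$ dominates $Y_n^\tau$, we get $s_n(\omega)=0$.

By (4), it follows that $\operatorname{rank}s_n\le\dim W$ for all $n$. This contradicts Proposition 5.1 and proves Theorem A. ∎

### Proof of Corollary B

If $Y(\mathbb Q_p)$ is nonempty, it is infinite. Since $\operatorname{Ch}(Y)$ is finite, there is a nonzero $\omega_Y\in\operatorname{Ann}(Y)$. The function $\langle\omega_Y,\lambda_Y\rangle$ vanishes on $Y(\mathbb Q)$. Its differential is $\omega_Y$, so its zeros are isolated, and by compactness there are finitely many.

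Each map $Y(\mathbb Q_p)\to X(\mathbb Q_p)$ is a proper local analytic isomorphism. Hence $\rho$ is locally analytic and has finitely many zeros. It vanishes on $X(\mathbb Q)$ because every rational point lifts to some $Y(\mathbb Q)$. ∎

### Proof of Corollary C

A point of the finite descent locus of $X$ lifts to the finite descent locus of a twist $Y=Y_\xi$ of level $n_0$ [St, Proposition 5.17]. This twist has points everywhere locally, so $\xi$ is unramified outside $S$.

The morphism $Q\mapsto[(2g_Y-2)Q-\kappa_Y]$ sends the lift into the finite descent locus of $J_Y$, which is the image of the profinite Selmer group [St, Corollary 6.2]. So the $p$-component of the lift lies in the finite set $\operatorname{Ch}(Y)$. There are only finitely many such $Y$. ∎

## References

[Ax] J. Ax, *Some topics in differential algebraic geometry I*, Amer. J. Math. 94 (1972).

[Be] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).

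[BLLS] N. Bergeron, P. Linnell, W. Lück, R. Sauer, *On the growth of Betti numbers in p-adic analytic towers*, Groups Geom. Dyn. 8 (2014).

[BS] L. A. Betts, J. Stix, *Galois sections and p-adic period mappings*, Ann. of Math. 201 (2025).

[CG] J. Coates, R. Greenberg, *Kummer theory for abelian varieties over local fields*, Invent. Math. 124 (1996).

[Do] N. Dogra, *Unlikely intersections and the Chabauty–Kim method over number fields*, arXiv:1903.05032.

[El] J. Ellenberg, *Upper bounds for the growth of Mordell–Weil ranks in pro-p towers of Jacobians*, arXiv:1001.4266.

[FK] T. Fukaya, K. Kato, *A formulation of conjectures on p-adic zeta functions in non-commutative Iwasawa theory*, Proc. St. Petersburg Math. Soc. XII (2006).

[Fo] J.-M. Fontaine, *Formes différentielles et modules de Tate des variétés abéliennes sur les corps locaux*, Invent. Math. 65 (1982).

[GM] S. Gajović, J. S. Müller, *Linear quadratic Chabauty*, arXiv, July 2023.

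[GR] O. Gabber, L. Ramero, *Almost Ring Theory*, Lecture Notes in Math. 1800 (2003).

[He] T. He, *Perfectoidness via Sen theory and applications to Shimura varieties*, arXiv:2407.14488.

[Ki] J. Kirby, *The theory of the exponential differential equations of semiabelian varieties*, Selecta Math. 15 (2009).

[Li] S. Lichtenbaum, *Duality theorems for curves over p-adic fields*, Invent. Math. 7 (1969).

[LL] M. Leonhardt, M. Lüdtke, *Affine Chabauty I, II*, arXiv:2511.15949, arXiv:2602.05643.

[Po] B. Poonen, *The S-integral points on the projective line minus three points via finite covers and Skolem's method*, in Arithmetic Geometry, Number Theory, and Computation (2021).

[Ra] M. Raynaud, *Courbes sur une variété abélienne et points de torsion*, Invent. Math. 71 (1983).

[Sc] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012).

[Se] S. Sen, *Lie algebras of Galois groups arising from Hodge–Tate modules*, Ann. of Math. 97 (1973).

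[Si] S. Siksek, *Explicit Chabauty over number fields*, Algebra Number Theory 7 (2013).

[St] M. Stoll, *Finite descent obstructions and rational points on curves*, Algebra Number Theory 1 (2007).

[Tr] N. Triantafillou, *Restriction of scalars Chabauty and the S-unit equation*, arXiv:2006.10590.

[Ze] S. Zehavi, *The Chabauty–Kim dimension inequality via noncommutative Iwasawa theory*, arXiv:2611.18218.
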